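# There is no vacuum black lens: five-dimensional biaxisymmetric black holes with connected horizon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider regular, asymptotically flat, stationary, biaxisymmetric vacuum black holes in five dimensions with connected horizon. We prove that every such black hole, degenerate or not, has the rod structure of the Myers–Perry black hole or of the black ring. In particular, the horizon is never a lens space $L(p,q)$ with $p\ge2$, and the exterior contains no bubbles. Together with known uniqueness theorems, this shows that the Myers–Perry and Pomeransky–Sen'kov solutions are the only non-degenerate ones. The proof applies the residue theorem to the monodromy matrix of the Breitenlohner–Maison linear system.

## 1. Introduction

Two families of asymptotically flat stationary vacuum black holes with connected horizon are known in five dimensions. They are the Myers–Perry solutions [MP], with horizon $S^3$, and the black rings of Emparan–Reall and Pomeransky–Sen'kov [ER, PS], with horizon $S^1\times S^2$. Both have symmetry $\mathbb R\times U(1)^2$. It has been an open problem whether there are others with this symmetry, and in particular whether a *black lens* exists.

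**Previous results.**

- Hollands and Yazadjiev [HY] showed that the horizon is $S^3$, $S^1\times S^2$ or $L(p,q)$, and that a solution is determined by its rod structure and angular momenta. Figueras and Lucietti [FL] extended this to degenerate horizons.
- Khuri, Weinstein and Yamada [KWY] constructed solutions for general rod structures, possibly with conical singularities.
- The explicit candidates for a black lens are singular [Ev, CT, TM]. Static examples are excluded by [GIS].
- Lucietti and Tomlinson [LT1] proved that the regular non-degenerate solutions with the Myers–Perry and black ring rod structures are exactly the known ones.
- The strongest result on rotating lenses is [LT2]. It treats the simplest $L(n,1)$ rod structure, which has one finite axis rod. Nonexistence is proved there for two singly spinning cases, and numerical evidence is given for the doubly spinning case.

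Black lenses and black holes with bubbles do exist in minimal supergravity [KL]. The four-dimensional vacuum balance problem was recently solved in [HKWX]. The existence of a vacuum black lens is still listed as open in [ST] (December 2026).

**New results.** We allow any number of rods and any angular momenta.

**Theorem 1.** *Consider a five-dimensional, asymptotically flat, stationary, biaxisymmetric vacuum black hole with connected horizon $H$, degenerate or not, which is regular in the sense of §2. Up to the signs of the rod vectors and the reflection $z\to-z$, $m_1\leftrightarrow m_2$, its rod structure is*
$$(0,1),\ H,\ (1,0)\qquad\text{or}\qquad (0,1),\ H,\ (0,1),\ (1,0).$$
*In particular, the horizon is $S^3$ or $S^1\times S^2$.*

These are the two rod structures treated in [LT1], so we obtain a full uniqueness theorem.

**Corollary 2.** *If the horizon is non-degenerate, the exterior is that of a Myers–Perry black hole or of a Pomeransky–Sen'kov black ring (a family which includes the Emparan–Reall rings).*

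For degenerate horizons we determine the rod structure only. Disconnected horizons are not treated.

**Method.** Aniceto, Câmara, Cardoso and Rosselló [ACCR] study the factorization
$$\mathcal M(w)=X(-1/\tau)^T\,g\,X(\tau)$$
of a monodromy matrix on the spectral curve. Their main tools are the independence of the left side from the spacetime point, evaluation at the fixed points of $\tau\mapsto-1/\tau$, and Liouville's theorem. They pass from $\mathcal M$ to a solution. We use the same tools in the opposite direction, to obstruct solutions.

Integrating the linear system along the rods goes back to Varzugin [V], and rationality of the resulting data in five dimensions is due to [LT1]. We reprove what we need. The new step is to attach a solution of the linear system to each axis rod and to pair these solutions using $\mathcal M$. The residues of the pairings have definite signs. This produces a contraction whose determinant and cofactors are determinants of rod vectors. A different positivity argument constrains the rod vectors of Riemannian toric ALE instantons; see [ADN].

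## 2. Setting

Let $\partial_t,m_1,m_2$ be the commuting Killing fields, with $m_1,m_2$ of period $2\pi$. Put
$$V=\operatorname{span}(\partial_t,m_1,m_2),\qquad \mathfrak t=\operatorname{span}(m_1,m_2),$$
and let $dt,d\phi^1,d\phi^2$ be the dual basis of $V^*$. A *regular black hole* is a smooth vacuum spacetime with the following properties. This is the standard setting; see [HY, Ch, FL] for its derivation from global hypotheses.

**(H1)** Off the axes, the exterior metric is $g_{AB}dx^Adx^B+e^{2\nu}(d\rho^2+dz^2)$ over the half-plane $\rho>0$. Here $g$ is a symmetric form on $V$ with $\det g=-\rho^2$. The $U(1)^2$ orbits are spacelike on and outside the horizon. The $\mathbb R\times U(1)^2$ orbits are timelike outside it.

**(H2)** The line $\rho=0$ consists of the horizon and finitely many intervals, the *axis rods*. On each axis rod a primitive vector $\ell\in\mathbb Zm_1+\mathbb Zm_2$ vanishes. A point where two axis rods meet is a *nut*, and there the two rod vectors have determinant $\pm1$.

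**(H3)** The horizon is a connected Killing horizon of some $\xi\in\partial_t+\mathfrak t$, with surface gravity $\kappa$.

- If $\kappa\neq0$, it is a rod centred at $z=0$, and the metric is smooth at the bifurcation surface.
- If $\kappa=0$, it is the point $\rho=z=0$ and has the usual near-horizon form [FL, §2.2]. That is, with $z+i\rho=Re^{i\vartheta}$, the positive function $R^2e^{2\nu}$ and the matrix $\hat g$ of $g$ in the frame $(\xi/R,m_1,m_2)$ are smooth in $(R,\cos\vartheta)$ up to $R=0$.

**(H4)** Near infinity there are Cartesian coordinates in which the Killing fields are the standard ones. The metric differs from the Minkowski metric by $O(r^{-2})$, and each derivative gains a power of $r^{-1}$. The right semi-infinite rod has vector $m_1$ and the left one has vector $m_2$.

With $A=g^{-1}dg$, $\star d\rho=-dz$ and $\star dz=d\rho$, the vacuum equations give
$$d(\rho\star A)=0.\tag{1}$$

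We give each axis rod the sign $\varepsilon=1$. We give a non-degenerate horizon rod the vector $\ell=\xi/\kappa$ and the sign $\varepsilon=-1$. A *corner* is a nut or an endpoint of a non-degenerate horizon.

We now record the local consequences of smoothness. The norm $|A|$ is taken with respect to $d\rho^2+dz^2$ and a fixed basis of $V$.

**(a) Rods.** Near an interior point of a rod, $g$ is smooth in $(\rho^2,z)$. Put $h(z)=g(0,z)$. Then
$$g(\ell,\cdot)=\rho^2E(z)\theta(z)+O(\rho^4),\qquad \theta(\ell)=1,\qquad E=\varepsilon e^{2\nu}|_{\rho=0}.$$
In a basis beginning with $\ell$ we have $g=\operatorname{diag}(\rho^2,1,1)G$, with $G$ smooth and invertible. Hence
$$\rho A_\rho=2\ell\otimes\theta+O(\rho^2),\qquad A_z=O(1),\qquad A_z\ell\in\mathbb R\ell+O(\rho^2).\tag{2}$$

**(b) Corners.** Let $\ell',\ell''$ be the rod vectors to the left and right of a corner $c$, with signs $\varepsilon',\varepsilon''$. They act as unit rotations (or a unit boost) in two orthogonal normal planes. Let $s_1,s_2$ be the radii in these planes, and $s^2=s_1^2+s_2^2$.

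Smooth invariant functions are smooth in $(s_1^2,s_2^2)$. So in a basis $(\ell',\ell'',e)$,
$$g=\operatorname{diag}(s_1^2,s_2^2,1)\,G,\qquad G|_c=\begin{pmatrix}\varepsilon'&0&*\\0&\varepsilon''&*\\0&0&g(e,e)\end{pmatrix},$$
with $G$ smooth and $g(e,e)\ne0$. Thus, for a constant $\lambda_c>0$,
$$\rho=\lambda_cs_1s_2(1+O(s^2)),\qquad e^{-\nu}=\lambda_cs(1+O(s^2)).$$
It follows that $\rho|A|$ and $\theta$ are bounded near $c$. On the right rod, $z-c=\lambda_cs_1^2/2+O(s_1^4)$, and therefore
$$\begin{gathered}h(\ell',\ell')=\frac{2\varepsilon'(z-c)}{\lambda_c}+O((z-c)^2),\qquad E=\frac{\varepsilon''}{2\lambda_c(z-c)}+O(1),\\ h(\ell',e)=O(z-c),\qquad \theta(\ell')=O(z-c).\end{gathered}\tag{3}$$

**(c) Infinity.** Let $r_1,r_2$ be the radii in the two rotation planes. Then $g=\operatorname{diag}(-1,r_1^2,r_2^2)G$, with $G=I+O(r^{-1})$ and corresponding derivative bounds. Hence $\rho\sim r_1r_2$ and $e^{-\nu}\sim r$. So $\rho|A|$ and $\theta$ are bounded near infinity, and $g=O(\rho+|z|)$. As $z\to+\infty$,
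$$h=2z\,(d\phi^2\otimes d\phi^2+o(1)),\qquad E\sim\frac1{2z},\qquad\theta\to d\phi^1.\tag{4}$$

**(d) Degenerate horizon.** Here $\det\hat g=-\sin^2\vartheta$, and (a) applies to $\hat g$ with $\sin\vartheta$ in place of $\rho$. So $\rho A$, $h$ and $\theta$ are bounded near $R=0$ in the frame $(\xi/R,m_1,m_2)$. Also $z^2E\to\Gamma_\pm>0$ as $z\to0^\pm$.

**Lemma 3.** *The lapse $N$, defined by $N^{-2}=-g^{-1}(dt,dt)$, satisfies $N\le1$.*

*Proof.* Write $g=-N^2dt^2+g_{ij}(d\phi^i-\Omega^idt)(d\phi^j-\Omega^jdt)$. Then
$$A^t{}_i=N^{-2}g_{ij}\,d\Omega^j,\qquad A^t{}_t=d\log N^2-\Omega^iA^t{}_i .$$
Regard $(\rho,z)$ as cylindrical coordinates on $\mathbb R^3$. Off the $z$-axis, (1) gives
$$\Delta\log N^2=N^{-2}g_{ij}\nabla\Omega^i\cdot\nabla\Omega^j\ge0.$$
By (H1) and (a)–(d), $N^2=\rho^2/\det(g|_{\mathfrak t})$ is bounded and tends to $1$ at infinity. A line is a polar set in $\mathbb R^3$, so $\log N$ extends to a subharmonic function on $\mathbb R^3$. The maximum principle gives the claim. ∎

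## 3. The monodromy form

Consider the linear system
$$dX=-\omega X,\qquad \omega=\frac{\tau^2A+\tau\star A}{1+\tau^2},\qquad w=z+\frac\rho2\Big(\frac1\tau-\tau\Big),\tag{5}$$
for $X$ with values in $V\otimes\mathbb C$. For fixed $w$, the last equation has two roots, $\tau$ and $-1/\tau$. For either root, the system is integrable by (1) [BM, ACCR].

The forms $\omega$ for the two roots add up to $A$, and $A^Tg=gA=dg$. This gives the basic identity:
$$g(X,X')\text{ is constant if }X,X'\text{ solve (5) for opposite roots.}\tag{6}$$

Let $w\notin\mathbb R$. The roots have modulus one exactly on the *cut* $\{z=\operatorname{Re}w,\ \rho\ge|\operatorname{Im}w|\}$. They coincide at its tip $p_w$, where $\tau=\pm i$. The complement of the cut is simply connected. From now on, a *solution* means a solution of (5) on this complement, for the root with $|\tau|<1$.

### Boundary transport

Near $\rho=0$ we have $\tau=\rho/(2(w-z))+O(\rho^3)$. By (a) and (b), solutions extend continuously to the rods and corners. On a rod they satisfy
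$$\partial_zX=\frac{\ell\,\theta(X)}{w-z}.$$
If $c$ is an endpoint of the rod, this integrates to
$$X(z)=X(c)+\frac{\ell\;Y_z(X(c))}{w-z},\qquad Y_z=\int_c^z\theta,\qquad Y_z(\ell)=z-c.\tag{7}$$

At a degenerate horizon there are two one-sided values $X(0^\pm)$. They are related by
$$X(0^+)=X(0^-)+\frac{\xi\,J(X(0^-))}{w},\tag{8}$$
where $J\in V^*$ is independent of $w$ and $J(\xi)=0$.

To see this, use (d). On a semicircle of small radius $R$,
$$\omega=\big(w^{-1}\xi\otimes j_R(\vartheta)+O(R)\big)d\vartheta,$$
where $j_R$ is real, bounded, independent of $w$, and annihilates $\xi$. So transport along the semicircle is $I-w^{-1}\xi\otimes\int j_R\,d\vartheta+O(R)$. By flatness, it converges as $R\to0$ to the transport from $0^-$ to $0^+$. This proves (8).

The *base points* are the corners, together with $0^\pm$ if $\kappa=0$. Transport between two base points is a real rational matrix function of $w$, equal to $I+O(1/w)$ at infinity. Its poles lie at base points in the closed interval between the two.

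### The form $q$

Near $p_w$ we have $\omega=O(\operatorname{dist}(\cdot,p_w)^{-1/2})$, so solutions have a limit at $p_w$. Define the symmetric bilinear form
$$q_w(X,X')=g(X,X')|_{p_w},$$
and write $q(X)=q(X,X)$. The boundary values of $\tau$ on the two sides of the cut are opposite roots. So by (6), at every point of the cut,
$$q_w(X,X')=g(X^{\rm left},X'^{\,\rm right}).\tag{9}$$
For a base point $c$, define the monodromy matrix $\mathcal M_c(w)$ by
$$q_w(X,X')=\mathcal M_c(w)\big(X(c),X'(c)\big).$$

**Lemma 4.**

1. *Let $z_-<z_+$ be interior points of rods. As a bilinear form in $X(z_-)$ and $X'(z_+)$, the pairing $q_w(X,X')$ extends holomorphically to the open disc with diameter $[z_-,z_+]$.*
2. *Each $\mathcal M_c$ is rational, with finite poles only at base points.*
3. *For $w$ on a rod with endpoint $c$,*
$$\mathcal M_c(w)=h(w)-4E(w)\,Y_w\otimes Y_w.\tag{10}$$
*In particular, $\mathcal M_c$ has real coefficients and $\det\mathcal M_c=4(w-c)^2$.*

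*Proof.* (1) Let $C$ be the semicircle from $z_-$ to $z_+$ in the $(\rho,z)$ half-plane. For $w$ in the disc and $(\rho,z)\in C$, the function $(w-z)^2+\rho^2$ does not vanish. It has a square root $S$ which is holomorphic in $w$ and positive for real $w$. The two roots
$$\tau_\mp=\frac{\rho}{w-z\pm S}$$
are distinct, and $\tau_\mp$ vanishes at $z_\mp$.

Transport $X(z_-)$ along $C$ using $\tau_-$, and transport $X'(z_+)$ using $\tau_+$. By (6), the inner product of the results is constant on the open semicircle. Its value at the top of $C$ is holomorphic in $w$. For non-real $w$, the semicircle crosses the cut once, and the value at the crossing is $q_w(X,X')$ by (9).

(2) By (1), (7) and (8), $\mathcal M_c$ is meromorphic on $\mathbb C$, with poles only at base points. For large $|w|$, take $z_\pm=\pm2|w|$. By scaling, on the left quarter circle we have $\tau_-=O(\rho/|w|)$ and $1/(1+\tau_-^2)=O(1)$. The same bounds hold for $\tau_+$ on the right quarter circle.

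By (c), $\omega=O(1/|w|)$ on these arcs, so both transports to the top are bounded. The transports from $c$ to $z_\pm$ are also bounded, and $g=O(|w|)$ at the top. Hence $\mathcal M_c=O(|w|)$, and $\mathcal M_c$ is rational by Liouville's theorem.

(3) Let $w=z+i\eta$, with $z$ on the rod and $\eta\downarrow0$. On the segment from $(0,z)$ to $p_w$, write $\tau=-is$ and $\rho=2\eta s/(1+s^2)$, with $0\le s\le1$. Then (5) becomes
$$\frac{dX}{ds}=\frac{s\rho A_\rho+i\rho A_z}{1+s^2}\,X .$$
Use a basis $(\ell/\eta,e_2,e_3)$ with $e_2,e_3$ fixed. By (2), the coefficient matrix is $\frac{2s}{1+s^2}\operatorname{diag}(1,0,0)+O(\eta)$. So transport along the segment is $\operatorname{diag}(2,1,1)+O(\eta)$.

In this basis, $g|_{p_w}=(E\oplus h)+O(\eta)$. By (7), the first component of $X(z)$ is $-iY_z(X(c))+O(\eta)$, and its other two components are those of $X(c)$. Letting $\eta\to0$ gives (10). The determinant formula follows from $Y_w(\ell)=w-c$ and $\det g=-\rho^2$. ∎

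A *section* is a family of solutions whose value at one base point, and hence at all of them, is a real rational function of $w$. The pairing of two sections is a real rational function.

**Lemma 5.**

1. *At a corner $c$, suppose $X(c)=(a'\ell'+a''\ell'')/(w-c)+O(1)$ as $w\to c$. Then*
$$q(X)=\frac{2(\varepsilon'a'^2-\varepsilon''a''^2)}{\lambda_c(w-c)}+O(1).\tag{11}$$
*Moreover,*
$$\mathcal M_c^{-1}=\frac{\lambda_c(\varepsilon'\ell'\otimes\ell'-\varepsilon''\ell''\otimes\ell'')}{2(w-c)}+O(1).\tag{12}$$
2. *Suppose $X(c)=(xm_1+ym_2)/w+O(w^{-2})$ as $w\to\infty$. Then $q(X)=2(y^2-x^2)/w+O(w^{-2})$. If $x=y=0$, then $q(X)=O(w^{-3})$.*
3. *If $\kappa=0$, then $\mathcal M_{0^\pm}$ is holomorphic and non-degenerate at $w=0$ in the frame $(\xi/w,m_1,m_2)$. For the adjacent rod vector $\ell$, we have $\mathcal M_{0^\pm}(\ell,\ell)=-4\Gamma_\pm+O(w)$.*

*Proof.* Since $\mathcal M_c$ is rational, its expansions can be read off from (10) along the real axis.

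(1) Put $s=w-c$. On the right rod, $Y_w(\ell')=O(s^2)$, $Y_w(\ell'')=s$ and $Y_w(e)=O(s)$. By (3), in the basis $(\ell',\ell'',e)$,
$$\mathcal M_c=\begin{pmatrix}2\varepsilon's/\lambda_c+O(s^2)&O(s^2)&O(s)\\O(s^2)&-2\varepsilon''s/\lambda_c+O(s^2)&O(s)\\O(s)&O(s)&g(e,e)|_c+O(s)\end{pmatrix}.$$
Both formulas follow.

(2) The hypothesis does not depend on $c$. For the rightmost base point, (4) gives
$$\mathcal M_c=2w(d\phi^2\otimes d\phi^2-d\phi^1\otimes d\phi^1)+O(1).$$

(3) In this frame, (d) gives $h=O(1)$, $Y_w=O(w)$ and $E\sim\Gamma_\pm/w^2$. The determinant in this frame is $4$. ∎

## 4. Sections attached to the axis rods

Let $\sigma=+$ denote the right side of the horizon and $\sigma=-$ the left side. Number the axis rods on side $\sigma$ *outwards from the horizon* as $I^\sigma_0,\dots,I^\sigma_{n_\sigma}$, with vectors $\ell_j^\sigma$. Thus $\ell^+_{n_+}=m_1$ and $\ell^-_{n_-}=m_2$.

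Let $c_k^\sigma$ be the inner endpoint of $I_k^\sigma$. The nuts are the points $c_k^\sigma$ with $1\le k\le n_\sigma$, and we write $\lambda^\sigma_k$ for their constants $\lambda_c$.

Let $b_j^\sigma$ be the section that equals
$$\frac{\ell_j^\sigma}{w-z}\qquad\text{on }I_j^\sigma .$$
Let $U^\sigma$ be the real vector space with basis $b^\sigma_0,\dots,b^\sigma_{n_\sigma}$, and let $U=U^-\oplus U^+$.

At infinity, each $u\in U$ has an expansion $L(u)/w+O(w^{-2})$, where
$$L(u)=x(u)m_1+y(u)m_2,\qquad L(b_j^\sigma)=\ell_j^\sigma .$$

At any corner $c$, the function $b_j^\sigma(c)$ has at most a simple pole at $w=c$. Its residue is a multiple of the rod vector on the side of $c$ that faces $I_j^\sigma$. This is clear if $c$ is an endpoint of $I^\sigma_j$. Otherwise, the value at the preceding base point is regular at $w=c$, and the claim follows from (7).

We can therefore define linear functionals on $U$ as follows.

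- At a nut $c=c_k^\sigma$, write $\operatorname{Res}_{w=c}u(c)=\alpha_k^\sigma(u)\,\ell^\sigma_{k-1}+\beta^\sigma_k(u)\,\ell^\sigma_k$. We also denote these functionals by $\alpha_c,\beta_c$.
- For $u\in U^\sigma$, the function $u(c_0^\sigma)$ takes values in $\mathfrak t\otimes\mathbb C$ and has at most a simple pole at $w=c_0^\sigma$. Write its residue as $\beta_0^\sigma(u)\ell_0^\sigma$. Set $\beta_0^\sigma=0$ on $U^{-\sigma}$.
- Set $\alpha^+_{n_++1}=x$, $\alpha^-_{n_-+1}=y$ and $\lambda^\sigma_{n_\sigma+1}=1$.

These functionals are triangular:
$$\begin{gathered}\alpha_k^\sigma(b_j^\sigma)=\begin{cases}1,&k=j+1,\\0,&k\le j,\end{cases}\qquad \beta_k^\sigma(b_j^\sigma)=\begin{cases}1,&k=j,\\0,&k>j,\end{cases}\\ \beta_k^\sigma|_{U^{-\sigma}}=0.\end{gathered}\tag{13}$$
So all the $\beta$'s together are coordinates on $U$, and the $\alpha^\sigma$'s are coordinates on $U^\sigma$.

By (11), at a nut $c$ on side $\sigma$,
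$$\operatorname{Res}_c\,q(u)=\frac{2\sigma}{\lambda_c}\big(\alpha_c(u)^2-\beta_c(u)^2\big).\tag{14}$$
If $\kappa\ne0$, then at $c=c_0^\sigma$,
$$\operatorname{Res}_c\,q(u)=-\frac{2\sigma}{\lambda_c}\big(\beta_0^\sigma(u)^2+\gamma^\sigma(u)^2\big).\tag{15}$$
Here $\gamma^\sigma(u)$ is the coefficient of $\xi/\kappa$ in the residue of $u(c)$. It vanishes on $U^\sigma$.

Give $U^\sigma$ the Euclidean norm
$$|u|^2=\sum_{k=1}^{n_\sigma+1}\frac{\alpha_k^\sigma(u)^2}{\lambda_k^\sigma}.$$
Define projections $P^\sigma:U\to U^\sigma$ by requiring $\alpha_k^\sigma(P^\sigma u)=\alpha_k^\sigma(u)$ for all $k$. Put
$$K=P^+|_{U^-}:U^-\to U^+,\qquad U_0=\ker L .$$

**Proposition 6.**

1. *$P^-|_{U^+}=K^*$.*
2. *There are constants $C_\pm>0$ such that, for all $u\in U_0$,*
$$\sum_{\text{nuts }c}\frac{|c|}{\lambda_c}\big(\alpha_c(u)^2-\beta_c(u)^2\big)\ \ge\ C_-\beta_0^-(u)^2+C_+\beta_0^+(u)^2.\tag{16}$$
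3. *$\|K\|<1$.*

*Proof.* Each part uses the fact that the finite residues of a rational function add up to its coefficient of $1/w$ at infinity.

**(1)** Let $u\in U^-$ and $u'\in U^+$. The function $q(u,u')$ has no pole on the horizon. This follows from (15) if $\kappa\neq0$, and from Lemma 4(1) with $z_\pm\in I_0^\pm$ if $\kappa=0$.

By (13) and (14), its residue at a nut on side $\sigma$ is $2\sigma\alpha_c(u)\alpha_c(u')/\lambda_c$. Its coefficient at infinity is $2y(u)y(u')-2x(u)x(u')$. Hence $\langle P^+u,u'\rangle=\langle u,P^-u'\rangle$.

**(2)** By Lemma 5(2), $w\,q(u)=O(w^{-2})$, so the residues of $w\,q(u)$ add up to zero. By (14), the nuts contribute twice the left side of (16).

If $\kappa\ne0$, then by (15) the endpoint $c=c^\sigma_0$ contributes at most $-2|c|\beta_0^\sigma(u)^2/\lambda_c$.

If $\kappa=0$, write $u=u^-+u^+$. The cross term $q(u^-,u^+)$ is regular at $0$, as in (1). By Lemma 5(3), the horizon contributes $-4\Gamma_-\beta_0^-(u)^2-4\Gamma_+\beta_0^+(u)^2$.

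**(3)** By (7), $dt(X)$ is constant along the whole left axis for every solution $X$. Define a section $a$ by
$$q(a,X)=dt(X)|_{\text{left axis}}\qquad\text{for all }X.$$
Since $\det\mathcal M_c=4(w-c)^2$, its poles lie at base points. We examine it in four places.

*Left nuts.* Here $a(c)=\mathcal M_c^{-1}dt$. This is regular at $w=c$ by (12), because $dt$ annihilates both rod vectors.

*Corners $c$ to the right of the horizon, including $c_0^+$ if $\kappa\neq0$.* Here $a(c)=\mathcal M_c^{-1}\psi$, where $\psi$ is $dt$ composed with transport from $c$ to the left axis. By (7), this transport is regular at $w=c$ and annihilates $\ell'$ there. By (12), $a(c)$ has at most a simple pole at $c$, with residue along $\ell''$. In particular, $a$ does not contribute to $\alpha_c$ at the right nuts.

*Infinity.* For $u\in U$ we have $q(a,u)=O(w^{-2})$, since $L(u)\in\mathfrak t$.

On the left semi-infinite rod, use (10) in the equation $\mathcal M_ca(c)=dt$. Evaluating on $m_2$ gives $Y_w(a(c))=0$, and then $h(a(c),\cdot)=dt$. So $q(a)=-N(0,w)^{-2}$ on this rod. Letting $w\to-\infty$ and using Lemma 3, we get
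$$q(a)=-1+\frac Mw+O(w^{-2}),\qquad M\ge0.$$

*The horizon.* Fix $u\in U^+$. We claim that, for some $\mu\in\mathbb R$, the residues of $q(u-\mu a)$ on the horizon have a non-positive sum.

Suppose $\kappa\ne0$. At $c_0^-$, the residues of $u$ and $a$ are both multiples of $\xi$. The residue of $a$ is nonzero by (12). Choose $\mu$ so that $u-\mu a$ is regular there. The residue of $q(u-\mu a)$ at $c_0^+$ is non-positive by (11).

Suppose $\kappa=0$. Let $Z_0,Z_1,Z_2$ be the sections with values $\xi/w,m_1,m_2$ at $0^-$. Let $\Lambda$ be their span over the functions holomorphic at $w=0$. By (8), the same frame at $0^+$ gives the same $\Lambda$, so $wu\in\Lambda$. By Lemma 5(3), $q$ is holomorphic and non-degenerate on $\Lambda$.

Thus $q(u,Z_0)$ has at most a simple pole at $0$; let $\mu$ be its residue. By Lemma 4(1), $q(u,Z_1)$ and $q(u,Z_2)$ are holomorphic at $0$. Also $q(a,Z_0)=1/w$ and $q(a,Z_1)=q(a,Z_2)=0$. So $u-\mu a$ pairs holomorphically with all of $\Lambda$, and hence belongs to $\Lambda$. Therefore $q(u-\mu a)$ is regular at $0$. This proves the claim.

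Now sum the residues of $q(u-\mu a)$. Dropping non-positive terms on the right gives
$$2\big(y(u)^2-x(u)^2\big)+\mu^2M\ \le\ -2\sum_{k=1}^{n_-}\frac{\alpha_k^-(u)^2}{\lambda_k^-}+2\sum_{k=1}^{n_+}\frac{\alpha_k^+(u)^2}{\lambda_k^+}.$$
Hence $|P^-u|\le|u|$ for all $u\in U^+$, and $\|K\|\le1$ by (1).

Finally, suppose $\|K\|=1$. Choose $v\ne0$ with $K^*Kv=v$, and put $u=v-Kv\neq0$. Then $P^+u=P^-u=0$. So all the $\alpha$'s vanish on $u$, including $x$ and $y$. By (16), all the $\beta$'s vanish on $u$ as well. Thus $u=0$, a contradiction. ∎

## 5. Proof of Theorem 1

Determinants of functionals on $U$ are taken in the basis $(b_j^\sigma)$. By (13) and Proposition 6, the determinant of all the $\alpha$'s, including $x$ and $y$, is
$$\delta=\det\begin{pmatrix}I&K^*\\K&I\end{pmatrix}=\det(I-K^*K),\qquad 0<\delta\le1-\|K\|^2.\tag{17}$$

Let $n=n_-+n_+$ be the number of nuts. Give $\mathbb R^n$, indexed by the nuts, the norm and dual norm
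$$\|\zeta\|^2=\sum_c\frac{|c|}{\lambda_c}\zeta_c^2,\qquad\|\eta\|_*^2=\sum_c\frac{\lambda_c}{|c|}\eta_c^2 .$$
Since $\delta\ne0$, the map $f=(\alpha_c):U_0\to\mathbb R^n$ is an isomorphism. Define
$$T=(\beta_c)\circ f^{-1}:\mathbb R^n\to\mathbb R^n .$$
By (16), $T$ is a contraction, and for $u\in U_0$,
$$\|Tf(u)\|=\|f(u)\|\quad\Longrightarrow\quad\beta_0^-(u)=\beta_0^+(u)=0.\tag{18}$$

For any $n$ functionals $\varphi=(\varphi_c)$ on $U$,
$$\det(\varphi\circ f^{-1})=\pm\det(x,y,\varphi)/\delta.\tag{19}$$
The nut functionals $\beta_c$ vanish on $b_0^\pm$ and are unitriangular on the other basis vectors. So (19) gives $|\det T|=p/\delta$, where $p=|\det(\ell_0^-,\ell_0^+)|$. Since $T$ is a contraction,
$$p\le\delta\le1.\tag{20}$$
A horizon $L(p,q)$ corresponds exactly to this value of $p$ [HY]. So (20) already excludes black lenses. Two cases remain.

### Case $p=1$

Here $|\det T|=1$, so the contraction $T$ is an isometry. By (18), $\beta_0^\pm=0$ on $U_0$.

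Suppose $n_\sigma\ge1$. Since $\ell_0^-,\ell_0^+$ form a basis of $\mathfrak t$, there is an element
$$u=b_1^\sigma+s\,b_0^\sigma+s'\,b_0^{-\sigma}\in U_0 .$$
We have $s'\ne0$, because $\ell_0^\sigma$ and $\ell_1^\sigma$ are independent. But $\beta_0^{-\sigma}(u)=s'$, a contradiction. So there are no nuts, and we have the first rod structure of Theorem 1.

### Case $p=0$

Here $n\ge1$, and we may choose signs so that $\ell_0^-=\ell_0^+$. Put
$$u_0=b_0^--b_0^+\in U_0,\qquad\zeta=f(u_0)\ne0.$$
By (13), $T\zeta=0$. So the adjugate of $T$ has the form $\operatorname{adj}T=\zeta\eta^T$ for some $\eta\in\mathbb R^n$. Its operator norm is the product of the $n-1$ largest singular values of $T$. Hence
$$\|\zeta\|\,\|\eta\|_*\le1.\tag{21}$$

**Step 1: two entries of $\eta$.** Suppose $n_\sigma\ge1$ and let $c=c_1^\sigma$. In the definition of $T$, replace $\beta_c$ by a functional $\varphi$ with $\varphi(u_0)=1$. By cofactor expansion, the new matrix has determinant $\eta_c$.

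We compute this determinant using (19). The remaining nut functionals $\beta$ vanish on $u_0,b_0^\sigma,b_1^\sigma$ and are unitriangular on the other basis vectors. On those three vectors, $(x,y,\varphi)$ has determinant $\pm\det(\ell_0^\sigma,\ell_1^\sigma)=\pm1$. Therefore
$$|\eta_{c_1^\sigma}|=1/\delta .$$

**Step 2: a chain of inequalities.** Put $\pi_\sigma=|P^\sigma u_0|$. Since $x(u_0)=y(u_0)=0$, the number $\pi_\sigma^2$ is the sum of $\zeta_c^2/\lambda_c$ over the nuts on side $\sigma$. In particular, $\pi_\sigma=0$ if $n_\sigma=0$.

The nut $c_1^\sigma$ is the closest to the origin on its side. Summing over the sides that have nuts, we get
$$\|\zeta\|^2\ge\sum_\sigma|c_1^\sigma|\,\pi_\sigma^2,\qquad\delta^2\|\eta\|_*^2\ge\sum_\sigma\frac{\lambda_1^\sigma}{|c_1^\sigma|}.\tag{22}$$
By (13), $|b_0^\sigma|^2\ge1/\lambda_1^\sigma$. Put $s_\sigma=\pi_\sigma/|b_0^\sigma|$. Then (21), (22) and the Cauchy–Schwarz inequality give
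$$\delta\ \ge\ \delta\|\zeta\|\|\eta\|_*\ \ge\ \sum_\sigma\sqrt{\lambda_1^\sigma}\,\pi_\sigma\ \ge\ s_-+s_+ .\tag{23}$$
In particular, $0\le s_\pm\le1$.

On the other hand, $P^+u_0=Kb_0^--b_0^+$ and $P^-u_0=b_0^--K^*b_0^+$. The triangle inequality gives
$$1-s_+\le\|K\|\frac{|b_0^-|}{|b_0^+|},\qquad1-s_-\le\|K\|\frac{|b_0^+|}{|b_0^-|}.$$
Multiplying these and using (17), we obtain
$$s_-+s_+\ \ge\ 1-\|K\|^2+s_-s_+\ \ge\ \delta+s_-s_+ .\tag{24}$$
Comparing with (23), we conclude that $s_-s_+=0$ and that equality holds throughout (21), (22) and (23).

**Step 3: all nuts lie on one side.** Suppose both sides have nuts. Equality in the Cauchy–Schwarz inequality makes the vectors
$$\big(\sqrt{|c_1^\sigma|}\,\pi_\sigma\big)_{\sigma=\pm}\qquad\text{and}\qquad\big(\sqrt{\lambda_1^\sigma/|c_1^\sigma|}\big)_{\sigma=\pm}$$
proportional. The first is nonzero because $\zeta\neq0$, so both $\pi_\sigma$ are positive. This contradicts $s_-s_+=0$. After a reflection, we may assume that $n_-=0$ and $n_+=n$.

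**Step 4: there is only one nut.** Equality in (22) shows that $\zeta$ is supported at $c_1^+$. Equality in (21) shows that $T$ is isometric on $\zeta^\perp$. Consider
$$W=f^{-1}(\zeta^\perp)=\{u\in U_0:\alpha_1^+(u)=0\},\qquad\dim W=n-1 .$$
By (18), $\beta_0^-=0$ on $W$. Since $U^-=\mathbb Rb_0^-$, this gives $W\subset U^+$. By (13), the condition $\alpha_1^+=0$ then gives
$$W\subset\operatorname{span}(b_1^+,\dots,b_n^+).$$
If $n\ge2$, then $L$ has rank two on this span, because $\ell_1^+$ and $\ell_2^+$ are independent. Since $W\subset\ker L$, this would force $\dim W\le n-2$. Hence $n=1$.

Thus $\ell_0^+=\ell_0^-=m_2$ and $\ell_1^+=m_1$. This is the second rod structure of Theorem 1. ∎
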